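\documentclass[twocolumn,nofootinbib]{revtex4}
\input{Qcircuit.tex}
\usepackage{amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\cH}{\mathcal{H}}

\begin{document}

\title{Provably Narrow Q-circuit Diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Q-circuit draws a quantum circuit diagram (QCD) once the user has chosen a column for every gate. We show how to choose the columns automatically, in expected polynomial time, so that a diagram on $n$ wires is within a factor $O(\log^3 n)$ of the narrowest possible, however many gates it has. Greedy placement can lose a factor of order $n$. Under a standard complexity assumption, every efficient method loses some power of $\log n$.
\end{abstract}

\maketitle

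\section{Introduction}

Has a circuit like this one ever run into your margin?
\[
\Qcircuit @C=.35em @R=.2em @!R {
& \ctrl{1} & \qw & \qw & \qw & \qw & \ctrl{2} & \qw & \qw & \qw & \qw & \qw & \qw & \qw\\
& \targ & \gate{H} & \gate{Z} & \gate{H} & \gate{Z} & \qw & \qw & \qw & \qw & \qw & \qw & \qw & \qw\\
& \qw & \qw & \qw & \qw & \qw & \targ & \ctrl{1} & \qw & \qw & \qw & \qw & \ctrl{2} & \qw\\
& \qw & \qw & \qw & \qw & \qw & \qw & \targ & \gate{H} & \gate{Z} & \gate{H} & \gate{Z} & \qw & \qw\\
& \qw & \qw & \qw & \qw & \qw & \qw & \qw & \qw & \qw & \qw & \qw & \targ & \qw
}
\]
\noindent Did you see that its twelve columns could be eight?\footnote{Appendix \ref{S:code} has the gate list and the code.}
\[
\Qcircuit @C=.35em @R=.2em @!R {
& \ctrl{1} & \ctrl{2} & \qw & \qw & \qw & \qw & \qw & \qw & \qw\\
& \targ & \qw & \gate{H} & \gate{Z} & \gate{H} & \gate{Z} & \qw & \qw & \qw\\
& \qw & \targ & \ctrl{1} & \ctrl{2} & \qw & \qw & \qw & \qw & \qw\\
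& \qw & \qw & \targ & \qw & \gate{H} & \gate{Z} & \gate{H} & \gate{Z} & \qw\\
& \qw & \qw & \qw & \targ & \qw & \qw & \qw & \qw & \qw
}
\]

Eastin and Flammia's Q-circuit \cite{EF} leaves this choice to the user, and so does quantikz \cite{Kay}. The packages qpic \cite{DK} and yquant \cite{Desef} place gates automatically, but we know of no drawing tool that guarantees a nearly minimal width. The best earlier guarantee we know comes from graph drawing. The coloring algorithm of Gutowski et al.\ \cite{Gut}, applied to a circuit, is within a factor $\min\{C,D\}$ of optimal. Here $D$ is the depth and $C$ is the largest number of gates that touch or cross one wire. Both can grow without bound as the circuit gets longer.

Write $\OPT$ for the least number of columns in which a given circuit can be drawn, with its wires in the given order.

\begin{theorem}\label{T:main}
There is a randomized algorithm, running in expected polynomial time, that turns any circuit on $n\ge2$ wires into a Q-circuit array with at most
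\[
\min\{\sqrt n,\ O(\log^3 n)\}\cdot\OPT
\]
columns of gates. The bound holds on every run. It does not depend on the number of gates or on how many wires each gate touches.
\end{theorem}

The factor $\sqrt n$ comes from a simple method, and readers with small circuits can stop after \S\ref{S:simple}. The main result is the factor $O(\log^3 n)$, proved in \S\ref{S:main}. Gates of unequal width are treated in \S\ref{S:extra}. Appendix \ref{S:hard} shows that a power of $\log n$ is unavoidable unless NP has quasi-polynomial time algorithms.

\section{Getting Started\label{S:start}}

Number the wires $1,\dots,n$ from the top. A {\it circuit} is a list of $N$ gates, each touching a nonempty set of wires. The {\it span} of a gate is the interval from its top wire to its bottom wire. For a wire $a$, let $P_a$ be the gates that touch $a$, in list order, and let $K_a\supseteq P_a$ be the gates whose span contains $a$. There is an {\it arc} $u\to v$ if $v$ directly follows $u$ in some $P_a$. Deleting an untouched wire does not change which spans meet, so we assume that no $P_a$ is empty.

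A {\it layout} of width $W$ gives each gate $v$ a column $c(v)\in\{1,\dots,W\}$ so that
\begin{enumerate}
\item $c(u)<c(v)$ for every arc $u\to v$, and
\item the gates in any one $K_a$ get different columns.
\end{enumerate}
The first rule keeps the gates on each wire in order, and the second keeps a vertical connector from running through another gate. $\OPT$ is the least width of a layout.

To typeset a layout, make an array with $n$ rows and columns $0,\dots,W+1$, and leave column $0$ empty. Enter gate $v$ in column $c(v)$ as follows.
{\small\begin{center}
\begin{tabular}{l|l}
\multicolumn{1}{c}{\itshape Part of the gate} & \multicolumn{1}{c}{\itshape Entry}\\ \hline
Symbol on one wire & \verb=\gate=, \verb=\targ= or \verb=\meter=\\
Box on adjacent wires & \verb=\multigate=, with \verb=\ghost= below\\
Control & \verb=\ctrl= with the offset to the target\\
Swap & two \verb=\qswap= joined by \verb=\qwx=
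\end{tabular}
\end{center}}
\noindent Fill the other entries with \verb=\qw=, or \verb=\cw= on a classical wire. Each gate stays inside its own span and column, so no two overlap. From now on we need only find a good layout.

\section{Simple Layouts\label{S:simple}}

\subsection{Greedy placement\label{S:greedy}}

The first diagram in the introduction comes from reading the list and putting each gate in the leftmost column that the rules allow. A variant puts it just after all earlier gates whose spans meet its own. This is a tabular version of keeping a running position for each wire, as yquant does.

Let's enlarge that example to $n=2m+1$ wires. For $i=1,\dots,m$, list a CNOT on wires $(2i-1,2i)$, then $2m$ single qubit gates on wire $2i$, then a CNOT on $(2i-1,2i+1)$. Under either greedy rule the second CNOT waits for the single qubit gates, and the next group waits for that CNOT. The width is $m(2m+2)$.

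Instead, put the two CNOTs in columns $2i-1$ and $2i$, and the single qubit gates in columns $2i+1,\dots,2i+2m$. This layout has width $4m$. Greedy placement therefore loses a factor of at least $(n+1)/4$.

\subsection{Slots}

A better plan is to sort the gates into groups, called {\it slots}, and to draw the slots one after another. The {\it load} of a slot $S$ is $\max_a|S\cap K_a|$.

\begin{lemma}\label{L:pack}
If every arc leads to a strictly later slot, we can find in polynomial time a layout whose width is at most the sum of the loads.
\end{lemma}

\begin{proof}
Use the usual coloring of intervals. Take the gates of a slot in order of their top wires, and give each the first of that slot's columns in which it fits. Every earlier gate in the way of $v$ spans the top wire of $v$, so the number of columns used is at most the load.
\end{proof}

\subsection{Layers\label{S:layers}}

The obvious slots are the {\it layers}, on which the bound of \cite{Gut} is also based. Layer $j$ holds the gates $v$ for which the longest directed path ending at $v$ has $j$ gates. There are $D\le\OPT$ layers. Let $x_j$ be the load of layer $j$.

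Gates in one layer touch disjoint sets of wires. If $x$ of them span wire $a$, their top wires are distinct and so are their bottom wires. Their spans then have total size at least $x+2(0+1+\dots+(x-1))=x^2$. All the spans in the circuit have total size $\sum_a|K_a|\le n\,\OPT$. By the Cauchy--Schwarz inequality,
\[
\sum_j x_j\le\Big(D\sum_jx_j^2\Big)^{1/2}\le\sqrt n\;\OPT .
\]
With Lemma \ref{L:pack}, this gives the first bound in Theorem \ref{T:main}.

Layers can do no better, up to a constant. Take $m$ bands of $2m$ wires. In band $i$, put $i-1$ single qubit gates on every wire, followed by $m$ CNOTs on disjoint pairs with nested spans. Each of the $m$ layers has load $m$. Drawing the bands independently takes fewer than $2m$ columns, so layering loses more than $m/2=\sqrt{n/8}$.

\section{Narrower Layouts: Distances, Delays and Collisions\label{S:main}}

In the last example the bands should slide past one another. We will use a linear program to measure how far any two gates can slide, and then slide them at random.

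\subsection{Distances between gates}

Here are two CNOTs with little room to slide.
\[
\Qcircuit @C=1em @R=.4em {
& \multigate{3}{U} & \ctrl{3} & \qw & \multigate{3}{V} & \qw\\
& \ghost{U} & \qw & \ctrl{1} & \ghost{V} & \qw\\
& \ghost{U} & \qw & \targ & \ghost{V} & \qw\\
& \ghost{U} & \targ & \qw & \ghost{V} & \qw
}
\]
They share no wire, but they can be no farther apart than $U$ and $V$ are. The triangle inequality records facts of this kind.

Our variables are a width $T$, a position $t_v$ for each gate, and a distance $\rho(u,v)$ for each pair of gates. We require that $\rho$ be symmetric, vanish when $u=v$, and obey the triangle inequality. Subject also to the following constraints, we minimize $T$:
\begin{gather}
1\le t_v\le T,\qquad |K_a|\le T,\label{E:range}\\
|t_u-t_v|\le\rho(u,v)\le T,\label{E:dom}\\
\rho(u,v)=t_v-t_u\quad\text{if $u$ precedes $v$ in some $P_a$},\label{E:wire}\\
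\sum_{u\in S}\rho(u,v)\ge\sum_{i=1}^{|S|}\lceil i/2\rceil .\label{E:spread}
\end{gather}
The last is imposed for all $a$, all $v\in K_a$ and all $S\subseteq K_a\setminus\{v\}$.

Any layout gives a solution, with $T=W$, $t_v=c(v)$ and $\rho(u,v)=|c(u)-c(v)|$. Constraint \eqref{E:spread} holds because at most two gates of $K_a$ lie at each positive distance from $v$, and none but $v$ lies at distance zero. Hence the minimum satisfies $T\le\OPT$. We can test \eqref{E:spread} by sorting the distances from each $v$, so the ellipsoid method solves the program in polynomial time \cite{GLS}. Fix an optimal solution. From here on, distance means $\rho$.

By \eqref{E:spread}, distinct gates of $K_a$ are at distance at least $1$. In particular $t_v-t_u\ge1$ on every arc. If $m\ge1$ other gates of $K_a$ lie within distance $r$ of $v\in K_a$, then \eqref{E:spread} gives $mr\ge m(m+1)/4$. Thus, for $v\in K_a$ and $r\ge1$,
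\begin{equation}\label{E:ball}
|\{u\in K_a:\rho(u,v)\le r\}|\le4r .
\end{equation}

\subsection{Gates that stand side by side}

The distance from a gate $v$ to a wire $b$ is
\[
d_b(v)=\min_{x\in P_b}\rho(v,x).
\]
Say that $u$ and $v$ are {\it side by side} if $|t_u-t_v|\le\rho(u,v)/2$. No wire can be near both of them. This is what will let us count wires in place of gates.

\begin{lemma}\label{L:side}
If $u$ and $v$ are side by side, then $d_b(u)+d_b(v)\ge\rho(u,v)/4$ for every wire $b$.
\end{lemma}

\begin{proof}
Let $x,y\in P_b$ be nearest to $u,v$ respectively, and put $d=d_b(u)+d_b(v)$. By \eqref{E:wire} and \eqref{E:dom},
\[
\rho(x,y)=|t_x-t_y|\le|t_u-t_v|+d .
\]
So $\rho(u,v)\le d+\rho(x,y)\le2d+\rho(u,v)/2$.
\end{proof}

\subsection{Ranking the wires}

Rank the wires in a uniformly random order. For $s\ge0$, the {\it leader} $\pi(v,s)$ is the highest ranked wire $b$ with $d_b(v)\le s$. One exists, since $v$ is at distance zero from its own wires. As $s$ grows, the leader changes only to wires of higher rank.

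Let $\ell(v)\le n$ be the number of different leaders of $v$. Put
\[
h=\lceil\log_2n\rceil,\qquad L=3h .
\]
Call $v$ {\it good} if $\ell(v)\le L$, and {\it bad} otherwise. Call an arc bad if either of its ends is bad.

\begin{lemma}\label{L:bad}
Each gate is bad with probability at most $1/n^2$.
\end{lemma}

\begin{proof}
List the wires by increasing $d_b(v)$, breaking ties by wire number. Every leader outranks all wires before it in this list. The $i$th wire does so with probability $1/i$, and these events are independent. Hence
\[
\Ex\,2^{\ell(v)}\le\prod_{i=1}^n(1+1/i)=n+1 .
\]
Markov's inequality gives $\Pr[\ell(v)>L]\le(n+1)2^{-L-1}\le n^{-2}$.
\end{proof}

A very long circuit may well contain bad gates, so the construction has to make room for them.

\subsection{Delays}

Let $\kappa=\lfloor\log_2T\rfloor$ and $Q=2^\kappa$. For $k=0,\dots,\kappa$, let $J_k=[2^{k-4},2^{k-3})$. For every wire $b$ and every such $k$, draw $\xi(b,k)$ uniformly from $\{0,1/Q,\dots,(Q-1)/Q\}$, independently of everything else. The {\it delay} of a gate is
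\[
\varphi(v)=\sum_{k=0}^{\kappa}\int_{J_k}\xi\big(\pi(v,s),k\big)\,ds .
\]
The integrands are step functions, so $\varphi$ is easy to compute, and $0\le\varphi(v)\le T$. Nearby gates get similar delays.

\begin{lemma}\label{L:lip}
$|\varphi(u)-\varphi(v)|\le\big(\ell(u)+\ell(v)\big)\rho(u,v)$.
\end{lemma}

\begin{proof}
The $J_k$ are disjoint, so the left side is at most the length of the set of $s$ with $\pi(u,s)\ne\pi(v,s)$. If $b=\pi(u,s)$ outranks $\pi(v,s)$, then
\[
d_b(u)\le s<d_b(v)\le d_b(u)+\rho(u,v).
\]
Such $s$ lie in $\ell(u)$ intervals of length $\rho(u,v)$, one for each leader of $u$. The other case is symmetric.
\end{proof}

To keep the delays from reversing an arc, we stretch the horizontal axis, and we stretch it further wherever an arc is bad. With $\lambda=4L+2$, put
\[
\Phi(t)=\lambda t+2n\sum_{\text{bad }u\to v}\text{length}\big([t_u,t_v]\cap[0,t]\big).
\]
Note that $\Phi$ depends on the ranking but not on the $\xi$'s. The lengths $t_v-t_u$ add up to at most $T$ along each wire, so Lemma \ref{L:bad} gives
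\begin{equation}\label{E:clock}
\Ex\,\Phi(T)\le\lambda T+2n\cdot\frac{2}{n^2}\cdot nT=(\lambda+4)T .
\end{equation}
Now put gate $v$ in slot number
\begin{equation}\label{E:slot}
\sigma(v)=\big\lfloor\Phi(t_v)+\varphi(v)\big\rfloor .
\end{equation}

\begin{lemma}\label{L:slots}
Every arc leads to a strictly later slot. Two good gates of $K_a$ that share a slot are side by side.
\end{lemma}

\begin{proof}
Let $u\to v$ be an arc, so that $r=\rho(u,v)=t_v-t_u\ge1$. If the arc is not bad, $\Phi$ rises along it by at least $\lambda r$, while $\varphi$ falls by at most $2Lr$ by Lemma \ref{L:lip}. If it is bad, $\Phi$ rises by at least $(\lambda+2n)r$ and $\varphi$ falls by at most $2nr$. In both cases the sum rises by at least $1$.

If distinct good gates $u,v\in K_a$ share a slot, then
\begin{align*}
\lambda|t_u-t_v|&\le|\Phi(t_u)-\Phi(t_v)|\\
&\le1+2L\rho(u,v)\le(2L+1)\rho(u,v).
\end{align*}
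Divide by $\lambda=2(2L+1)$.
\end{proof}

Lemma \ref{L:pack} now turns the slots into a layout, whatever the random choices were. It remains to bound its width.

\subsection{How to count collisions}

In this subsection we fix the ranking and a wire $a$, so that only the $\xi$'s are random. Let $G$ be the set of good gates in $K_a$. For $S\subseteq G$, let $q(S)$ be the probability that all of $S$ lands in one slot. Put $\Gamma=9216L$.

\begin{lemma}\label{L:count}
For every $p\ge1$,
\[
\sum_{S\subseteq G,\ |S|=p}q(S)\le(4\Gamma)^{p-1}\,T .
\]
\end{lemma}

To see the idea, take two gates that are side by side at distance about $2^k$. Their leaders on $J_k$ differ, so their delays contain independent terms, and they are unlikely to collide. On the other hand, a gate may have about $2^k$ partners at that distance, and there may be very many values of $k$. The saving is that one of the two gates must change its leader near radius $2^k$, and a good gate does so for only $O(L)$ values of $k$.

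\begin{proof}
For $v\in G$, let $g_k(v)$ be the number of points in $(2^{k-4},2^{k+2})$ at which $\pi(v,\cdot)$ changes. A point lies in at most six of these intervals, so
\begin{equation}\label{E:g}
\sum_kg_k(v)\le6L .
\end{equation}

{\it Histories.} We record the merging of gates with objects called histories. Each has a set of gates, a head and a weight. A single gate of $G$ is a history, with itself as head and with weight $1$. Next, suppose that $\cH$ and $\cH'$ are histories with no gate in common, that $v$ is the head of $\cH$, and that all gates of $\cH'$ lie within $6\cdot2^k$ of $v$, where $0\le k\le\kappa$. Then $(\cH,\cH',k)$ is a history. It has the gates of both, the head of $\cH'$, and the weight
\[
\wt(\cH)\,\wt(\cH')\,\frac{64\,g_k(v)}{2^k}.
\]

Define $M_1=1$ and $M_p=\Gamma\sum_{i=1}^{p-1}M_iM_{p-i}$. We claim that for every $A\subseteq G$, the histories with $p$ gates, all in $A$, have total weight at most $|A|M_p$. This is clear for $p=1$. For larger $p$, fix $k$ and a first part $\cH$ with $i$ gates and head $v$. By \eqref{E:ball} and induction, the possible $\cH'$ have total weight at most $24\cdot2^kM_{p-i}$. Summing over $k$ with \eqref{E:g}, the histories with first part $\cH$ weigh at most
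\[
\wt(\cH)\cdot64\cdot24\cdot6L\cdot M_{p-i}=\wt(\cH)\,\Gamma M_{p-i}.
\]
The possible $\cH$ weigh at most $|A|M_i$ in total, and summing over $i$ proves the claim. The numbers $M_p/\Gamma^{p-1}$ are the Catalan numbers $1,1,2,5,\dots$, so $M_p\le(4\Gamma)^{p-1}$.

Since $|G|\le T$, it now suffices to find, for every $S$ with $q(S)>0$, a history with gate set $S$ and weight at least $q(S)$. Fix such an $S$. By Lemma \ref{L:slots}, any two of its gates are side by side.

{\it Merging the gates of $S$.} We remove gates in rounds $k=0,\dots,\kappa$, without looking at the $\xi$'s. Each surviving gate heads a history, and the gate sets of these histories partition $S$. At the start of round $k$,
\begin{enumerate}
\item[(i)] any two survivors are at least $2^k$ apart, and
\item[(ii)] each history lies within $2^{k+1}$ of its head.
\end{enumerate}
Both hold for $k=0$, when every gate is its own history.

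By (i) and Lemma \ref{L:side}, no wire is at distance less than $2^{k-3}$ from two different survivors $v$ and $v'$. Hence
\begin{equation}\label{E:private}
\pi(v,s)\ne\pi(v',s')\quad\text{for all }s,s'\in J_k .
\end{equation}
In round $k$ the survivors take turns in decreasing order of the rank of $\pi(\cdot,2^{k-4})$. There are no ties, by \eqref{E:private}. If $u$ still survives at its turn, it absorbs, one at a time, every other survivor $v$ with $\rho(u,v)<2^{k+1}$. To absorb $v$ means to remove it and to replace the history $\cH_u$ of $u$ by $(\cH_v,\cH_u,k)$.

Such a $v$ has not had its turn, or it would have absorbed $u$. So $\cH_v$ still lies within $2^{k+1}$ of $v$. It follows that $\cH_u$ stays within $2^{k+2}$ of $u$ throughout the round, and hence within $6\cdot2^k$ of each gate that $u$ absorbs. Thus each new triple is a history, and (i) and (ii) hold for the next round. Since $2^{\kappa+1}>T$, only one gate survives the last round.

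{\it The cost of one absorption.} Suppose $u$ absorbs $v$ in round $k$, and let $S'$ be the set of survivors just before it does. The wire $\pi(u,2^{k-4})$ outranks $\pi(v,2^{k-4})$, and its distance from $v$ is at most $2^{k-4}+2^{k+1}<2^{k+2}$. So the leader of $v$ changes somewhere in $(2^{k-4},2^{k+2})$, which means that $g_k(v)\ge1$.

Gate $v$ has at most $g_k(v)+1\le2g_k(v)$ leaders on $J_k$. One of them, say $b$, therefore leads on a part of $J_k$ of length
\[
x\ge\frac{2^{k-5}}{g_k(v)} .
\]
The variable $\xi(b,k)$ has coefficient $x$ in $\varphi(v)$. By \eqref{E:private}, it does not occur in the delay of any other gate of $S'$.

Condition on all the other $\xi$'s. This fixes the slots of $S'\setminus\{v\}$. At most $Q/x+1$ of the $Q$ values of $\xi(b,k)$ put $v$ in the slot of $u$. Since $x\le Q$, this has probability at most $2/x$. Therefore
\[
q(S')\le\frac{64\,g_k(v)}{2^k}\;q(S'\setminus\{v\}).
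\]
A single gate has $q=1$. Multiplying over all absorptions shows that $q(S)$ is at most the weight of the final history.
\end{proof}

\subsection{Adding up the columns}

We can now finish the proof of Theorem \ref{T:main}. Let $X_{a,j}$ be the number of good gates of $K_a$ in slot $j$, and take $p=h+1$. Lemma \ref{L:count} holds for every ranking, so
\begin{equation}\label{E:moment}
\Ex\sum_j\binom{X_{a,j}}{p}\le(4\Gamma)^{p-1}T .
\end{equation}
If $X\ge8\Gamma p$, then $\binom Xp\ge(X/p)^p\ge(X/p)(8\Gamma)^{p-1}$. Every slot $j$ therefore satisfies
\[
\max_aX_{a,j}\le8\Gamma p+\frac{p}{(8\Gamma)^{p-1}}\sum_a\binom{X_{a,j}}p .
\]
Its load is at most this quantity plus the number of bad gates in it.

Sum these three terms over the nonempty slots and take expectations. There are at most $\Phi(T)+T$ such slots, so by \eqref{E:clock} the first term contributes at most $8\Gamma p(\lambda+5)T$. By \eqref{E:moment}, the second contributes at most $pn2^{1-p}T\le pT$. Finally, $N\le nT$ by \eqref{E:range}, so by Lemma \ref{L:bad} the bad gates contribute at most $T$. The width $W$ given by Lemma \ref{L:pack} thus obeys
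\[
\Ex\,W\le\beta T,\qquad\beta=8\Gamma p(\lambda+5)+p+1 .
\]
Each of $\Gamma$, $p$ and $\lambda$ is $O(\log n)$, so $\beta=O(\log^3n)$.

Here is the whole algorithm.
\begin{enumerate}
\item Solve the linear program.
\item Draw the ranking and the $\xi$'s, and form the slots \eqref{E:slot}.
\item Apply Lemma \ref{L:pack}. If $W>2\beta T$, return to step 2.
\item Typeset the narrowest of this layout, the layered layout and the greedy layouts.
\end{enumerate}
By Markov's inequality, step 2 runs at most twice on average. The output has width at most $2\beta T\le2\beta\,\OPT$, and at most $\sqrt n\,\OPT$ by \S\ref{S:layers}. This proves Theorem \ref{T:main}. Step 4 also ensures that the output is never wider than greedy placement.

\section{Finishing Touches: Wide Gates and Other Diagrams\label{S:extra}}

\subsection{Wide gates\label{S:wide}}

A box with a long label takes more room than a CNOT. Give gate $v$ a positive integer width $w_v\le w_{\max}$, including the gap set by \verb=@C=. A column is as wide as its widest gate, and the {\it printed width} of a layout is the sum of its column widths.

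We can imitate a wide gate by repeating a narrow one. Suppose a gate is listed $3w$ times in a row, and call copies $w+1,\dots,2w$ the {\it middle} copies. A {\it $w$-block} is a set of columns of the form $\{(i-1)w+1,\dots,iw\}$. Each middle copy has at least $w$ copies on either side. So in any layout,
\begin{itemize}
\item[($*$)] a $w$-block that contains a middle copy lies between the first copy and the last.
\end{itemize}

\begin{corollary}
In expected time polynomial in the circuit size and $w_{\max}$, one can find a layout whose expected printed width is within a factor $O(\log^4n\cdot\log(2w_{\max}))$ of the least possible.
\end{corollary}

\begin{proof}
Round the widths up to powers of two. This at most doubles the least printed width; call its new value $R$. Replace each gate $v$ by $3w_v$ copies. Splitting each column of width $w$ into $3w$ columns shows that the new circuit has a layout of width $3R$. Theorem \ref{T:main} finds one of width $W=O(\log^3n)R$.

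Let each gate $v$ choose one of its middle copies, uniformly and independently, and assign $v$ to the $w_v$-block containing that copy. Treat the blocks as slots, ordered by their left ends with ties broken arbitrarily. By ($*$), every arc leads to a later slot, so Lemma \ref{L:pack} applies.

A $w$-block contains at most $w$ copies that span wire $a$. The number $Y_a$ of gates of $K_a$ assigned to it is thus a sum of independent indicators with total mean at most $1$, and $\Ex\,2^{Y_a}\le e$. By Jensen's inequality the expected load is at most $\log_2\Ex\sum_a2^{Y_a}\le\log_2(en)$. Each column of this slot has width $w$, and by ($*$) at most $W/w$ of the $w$-blocks can be chosen. So each of the $O(\log(2w_{\max}))$ widths contributes at most $W\log_2(en)$ in expectation.
\end{proof}

\subsection{Mixed interval graphs}

The problem studied in \cite{Gut} starts from $N$ intervals, with an acyclic set of arcs joining some of the intersecting pairs. It asks for a coloring with the fewest colors in which intersecting intervals differ and colors increase along arcs. The ratio proved there is the smaller of the clique number and the number of vertices on a longest directed path. That ratio can be polynomial in $N$.

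\begin{corollary}
Mixed interval graphs can be colored within a factor $O(\log^3N)$ of optimal in expected polynomial time.
\end{corollary}

\begin{proof}
Enlarge the intervals slightly, without creating new intersections, so that all endpoints are distinct. Put a wire at each endpoint. For each arc, put another wire at a new point common to its two intervals. Turn each interval into a gate that touches the wires of its endpoints and of its arcs, and list the gates in topological order. The layouts of this circuit are exactly the proper colorings, and it has $O(N^2)$ wires.
\end{proof}

\section{Acknowledgments}

The proof borrows several ideas. Constraint \eqref{E:spread} is a spreading constraint in the sense of Even, Naor, Rao and Schieber \cite{ENRS}. Random delays come from Leighton, Maggs and Rao \cite{LMR} and from Shmoys, Stein and Wein \cite{SSW}. Mapping a metric to a line and counting the subsets that collide is Feige's approach to bandwidth \cite{Feige}.

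The leaders of a gate form a least-element list, as in Cohen \cite{Cohen}. The same ranking underlies the random partitions of C\u{a}linescu, Karloff and Rabani \cite{CKR} and of Fakcharoenphol, Rao and Talwar \cite{FRT}. Charging only the scales at which a neighborhood grows appears in \cite{FRT} and in Krauthgamer, Lee, Mendel and Naor \cite{KLMN}.

\appendix
\section{Why a Logarithm Is Needed\label{S:hard}}

In {\it unique-machine precedence scheduling} with unit jobs \cite{Davies}, each job takes one time step on a prescribed machine. A machine runs one job at a time, and an acyclic set of arcs says which jobs must finish before which others start. The goal is to minimize the number of steps.

Guruswami, Ren and Tang \cite{GRT} prove that approximating this problem within any constant is NP-hard. They also prove that, for some $\gamma>0$, it has no polynomial time $(\log m)^\gamma$-approximation on instances of size $m$ unless $\mathrm{NP}\subseteq\mathrm{DTIME}(m^{\mathrm{polylog}\,m})$. Both results carry over to diagrams.

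\begin{theorem}
Approximating $\OPT$ within any constant is NP-hard, even for circuits of CNOT gates. For some $\gamma'>0$, no deterministic polynomial time algorithm achieves a factor $(\log n)^{\gamma'}$ unless NP has quasi-polynomial time algorithms.
\end{theorem}

\begin{proof}
Take a scheduling instance with $r$ arcs, and put $w=2r+1$. Give each machine its own band of wires. Give each job $j$ its own pair of wires $x_j,y_j$ in the band of its machine, with the pairs in each band nested. Give each arc $j\to j'$ its own wire $z$ below the bands, an {\it exit} CNOT on $(x_j,z)$, and an {\it entry} CNOT on $(z,x_{j'})$.

Go through the jobs in topological order. For each job $j$, list its entries, then $3w$ copies of a CNOT on $(x_j,y_j)$, then its exits. For an arc $j\to j'$, every layout puts all copies of $j$ before all copies of $j'$.

Suppose the best schedule has $\tau$ steps. For each step, draw the entries of its jobs one per column, then the copies of all its jobs in $3w$ shared columns, then the exits one per column. This gives $\OPT\le3w\tau+2r\le4w\tau$.

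Conversely, take a layout of width $W$. Any $i$ jobs of one machine have $iw$ middle copies, all in different columns, and these meet at least $i$ of the $w$-blocks. By Hall's theorem we can match the jobs of each machine to distinct blocks, each containing a middle copy of its job. Use the block numbers as time steps. By ($*$) in \S\ref{S:wide}, this schedule respects the arcs and has at most $W/w$ steps.

A factor $\alpha$ for layouts therefore gives a factor $4\alpha$ for scheduling. The number of wires is linear in the size of the instance, so both claims follow, the second for any $\gamma'<\gamma$.
\end{proof}

The reduction is deterministic, so randomized algorithms are ruled out under the randomized form of the assumption. Read in the other direction, it turns Theorem \ref{T:main} into a polylogarithmic ratio for the scheduling problem. The polynomial hardness conjectured in \cite{Davies} would thus imply $\mathrm{NP}=\mathrm{ZPP}$.

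\section{Limitations and Future Work}

\begin{enumerate}
\item The algorithm has not been implemented. It is meant as a preprocessor that writes Q-circuit code.
\item The leading constant in $\beta$ is in the millions. For any diagram that fits on a page, $\sqrt n$ is the better of our two bounds.
\item The best exponent of $\log n$ lies between $\gamma'$ and $3$, and we do not know it.
\item We keep the wires in the given order, and we never exchange gates that share a wire, even when they commute.
\item A deterministic version of \S\ref{S:main} remains to be found.
\end{enumerate}

\section{Code for the Introduction\label{S:code}}

Both diagrams show the case $m=2$ of \S\ref{S:greedy}, with the gate list
{\small\begin{verbatim}
CNOT(1,2) H(2) Z(2) H(2) Z(2) CNOT(1,3)
CNOT(3,4) H(4) Z(4) H(4) Z(4) CNOT(3,5)
\end{verbatim}}
\noindent The first diagram puts the $i$th gate in column $i$. The code for the second is
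{\small\begin{verbatim}
\Qcircuit @C=.35em @R=.2em @!R {
  & \ctrl{1} & \ctrl{2} & \qw & \qw & \qw &
    \qw & \qw & \qw & \qw\\
  & \targ & \qw & \gate{H} & \gate{Z} &
    \gate{H} & \gate{Z} & \qw & \qw & \qw\\
  & \qw & \targ & \ctrl{1} & \ctrl{2} & \qw &
    \qw & \qw & \qw & \qw\\
  & \qw & \qw & \targ & \qw & \gate{H} &
    \gate{Z} & \gate{H} & \gate{Z} & \qw\\
  & \qw & \qw & \qw & \targ & \qw & \qw &
    \qw & \qw & \qw
}
\end{verbatim}}
\noindent This layout was found by hand. It is optimal, because the six gates of $K_4$ need different columns and all must follow the first two CNOTs.

\section{Table of Symbols}

{\small\begin{center}
\begin{tabular}{l|l}
\multicolumn{1}{c}{\itshape Symbol} & \multicolumn{1}{c}{\itshape Meaning}\\ \hline
$n$, $N$ & Numbers of wires and gates\\
$P_a$, $K_a$ & Gates that touch, and that span, wire $a$\\
$T$, $t_v$, $\rho$ & Width, positions and distances in the program\\
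$d_b(v)$ & Distance from gate $v$ to wire $b$\\
$\pi(v,s)$ & Leader of $v$ at radius $s$\\
$\ell(v)$ & Number of leaders of $v$\\
$g_k(v)$ & Changes of leader near radius $2^k$\\
$\varphi$, $\Phi$, $\sigma$ & Delay, stretched axis and slot\\
$q(S)$ & Probability that $S$ lands in one slot\\
$h$, $L$ & $\lceil\log_2n\rceil$ and $3h$\\
$\lambda$, $\Gamma$ & $4L+2$ and $9216L$
\end{tabular}
\end{center}}

\end{document}
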